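\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{KN}{The Karafyllia--Ntalampekos theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cbar}{\overline{\mathbb{C}}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wD}{\widehat{D}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
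\renewcommand{\Re}{\operatorname{Re}}

\title{The corona theorem for Gromov hyperbolic plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a plane domain that is Gromov hyperbolic in its quasihyperbolic or Poincar\'e metric. We prove the corona theorem for $H^\infty(\Omega)$. In particular, it holds for every uniform domain, whatever its connectivity, with no condition on the analytic capacity of the boundary. The proof uses duality on a tree of clusters of boundary components. Its main step bounds a weighted sum of the oscillations of a bounded analytic function by the mass of an annihilating measure. This bound comes from the convexity of the Euclidean norm of the moments of the measure and of the trace norm of their Hankel matrices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $H^\infty(\Omega)$ be the algebra of bounded analytic functions on a domain $\Omega\subsetneq\C$. A vector $f=(f_1,\dots,f_N)$ of such functions is called \emph{corona data} if, for some $\delta>0$,
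\begin{equation}\label{eq:data}
\delta\le|f(z)|\le1\qquad(z\in\Omega),
\end{equation}
where $|\cdot|$ is the Euclidean norm. The \emph{corona theorem} holds for $\Omega$ if, for all corona data, the equation $\sum_jf_jg_j=1$ has a solution with $g_j\in H^\infty(\Omega)$. Equivalently, the point evaluations are dense in the maximal ideal space of $H^\infty(\Omega)$.

Carleson \cite{Ca62} proved the corona theorem for the disk. It extends to finitely connected domains, and it fails on a Riemann surface constructed by Cole (see \cite{Gam78}). Deciding it for infinitely connected plane domains is an old problem, studied by Gamelin \cite{Gam70} and Behrens \cite{Be} and listed as open as recently as in \cite{Xi}. Behrens treated certain sequences of disks that converge to a point. Carleson \cite{Ca83} treated complements of homogeneous subsets of the line, and Garnett and Jones \cite{GJ} removed the homogeneity. These theorems have been extended to subsets of certain curves \cite{Mo,Ne,EG}. Jones and Marshall \cite{JM} proved the corona theorem when the critical points of Green's function form an interpolating sequence. Handy \cite{Ha} proved it for the complement of a square Cantor set in which the relative width of the gaps of the $n$th generation is $o(1/\log\log n)$. His theorem does not apply when the relative width is constant, and by an observation of Jones recorded in \cite{Ha}, neither does the condition of Jones and Marshall.

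We solve the problem for a conformally invariant class of domains. The quasihyperbolic metric of $\Omega$ is $|dz|/\dist(z,\partial\Omega)$, and $\Omega$ is \emph{Gromov hyperbolic} if the geodesic triangles of this metric are uniformly thin. If $\Omega$ has a Poincar\'e metric, then that metric gives the same notion, by Buckley and Herron \cite{BH}.

\begin{theorem}\label{thm:main}
The corona theorem holds for every Gromov hyperbolic plane domain.
\end{theorem}

A domain $\Omega$ is \emph{$A$-uniform} if any $z,w\in\Omega$ are joined by a curve in $\Omega$ of length at most $A|z-w|$ such that each point $\zeta$ of the curve cuts off a part of length at most $A\dist(\zeta,\partial\Omega)$. Uniform domains and their quasiconformal images are Gromov hyperbolic \cite{BHK,GO}. A compact set is \emph{uniformly disconnected} if, for some $c>0$, no two distinct points $z,w$ of the set are joined by a finite chain in the set with steps at most $c|z-w|$. The complement of such a set is uniform \cite{Ma}.

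\begin{corollary}\label{cor:main}
The corona theorem holds for every quasiconformal image of a uniform plane domain. In particular, it holds for the complement of every uniformly disconnected compact set, such as a square Cantor set whose relative gap widths are bounded below.
\end{corollary}

The complement of a uniform domain may have infinitely many nondegenerate components, with smaller components accumulating at every boundary point of each of them. Its analytic capacity may be arbitrarily small at some places and scales and large at others. Theorem~\ref{thm:main} does not settle the problem for all plane domains, and it does not contain the theorems of \cite{GJ} and \cite{Ha}.

A \emph{circle domain} is a domain whose complementary components are closed disks or points. We use the following result, normalized by a M\"obius transformation.

\begin{KN}[{\cite[Theorems~1.2 and~1.4]{KN}}]
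Every Gromov hyperbolic domain is conformally equivalent to a circle domain $\Omega'\subset\Cbar$ such that $\infty\in\Omega'$ and $\Omega'\setminus\{\infty\}$ is uniform.
\end{KN}

A point is removable for bounded analytic functions, so Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:circle}
Let $E\subset\C$ be a nonempty compact set whose components are disks or points, and suppose that $\Omega=\C\setminus E$ is $A$-uniform. If $f$ satisfies \eqref{eq:data}, then there are $g_j\in H^\infty(\Omega)$ with $\sum_jf_jg_j=1$ and $\|g_j\|_\infty\le C(A,N,\delta)$.
\end{theorem}

We follow H\"ormander \cite{Ho} in passing to a $\db$-equation, and Wolff (see \cite[Chapter~VIII]{Ga}) in solving it by duality. The dual objects are measures $\sigma$ near $E$ whose Cauchy transforms $k$ vanish on a neighborhood of $E$. We arrange $E$ in a tree of clusters. The main new step is Theorem~\ref{thm:osc}: the size of $k$ around a cluster, multiplied by a fixed power of the oscillation there of a bounded analytic function $F$, has sum at most $C\|\sigma\|$ over the tree.

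The moments $\int F^j\,d\sigma$ over the clusters form a vector-valued martingale, and the increments of its norm have bounded sum. The use of these increments to single out the places where the direction of a martingale changes is familiar from Ayoush, Stolyarov and Wojciechowski \cite{ASW}. Where the direction is nearly constant, we find a polynomial $x$ such that $kx(F)$ is nearly analytic across $E$, and this gives geometric decay along the tree. The trace norm of the Hankel matrix of the moments controls the generations that pass before the decay takes effect.

The paper is arranged as follows. Section~\ref{sec:prelim} constructs the tree and introduces the moments. Section~\ref{sec:one} compares one generation of the tree with the next. Section~\ref{sec:osc} proves the oscillation estimate, and Section~\ref{sec:solution} deduces Theorem~\ref{thm:circle}.

From now on $\Omega$ and $E$ are as in Theorem~\ref{thm:circle}, and $d(z)=\dist(z,E)$. The letters $C$ and $c$ stand for positive constants that may vary, and $a\lesssim b$ means $a\le Cb$. These constants depend on $A$ and on any fixed degrees of polynomials, and in Section~\ref{sec:solution} also on $N$ and $\delta$. An integral with no measure indicated is taken with respect to area.

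\section{Preliminaries}\label{sec:prelim}

\subsection{Oscillation of bounded analytic functions}

Let $F$ be a nonconstant analytic function in $\Omega$ with $|F|\le1$. For $z,w\in\Omega$ set
\[
\theta(z)=\frac1{2e}\sup_{B(z,d(z)/2)}|F-F(z)|,\qquad y(z)=\log\frac1{\theta(z)},\qquad
\Lambda(z,w)=\frac{(d(z)+d(w)+|z-w|)^2}{d(z)d(w)}.
\]
Thus $\theta\le1/e$ and $y\ge1$.

\begin{lemma}\label{lem:harnack}
There is $\beta=\beta(A)\ge1$ such that the following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $y(z)\lesssim\Lambda(z,w)^\beta y(w)$ for all $z,w\in\Omega$.
\item If $\Lambda(z,w)\lesssim1$, then $|F(w)-F(z)|\lesssim\theta(z)^c$.
\item If $d(z)\lesssim r\le d(z)/10$ and $|a|\le2$, then the means of $\log|F-a|$ and $\log|rF'|$ over $B(z,r)$ are at least $-Cy(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the three circles theorem, replacing $1/2$ in the definition of $\theta$ by another fixed number in $(0,1)$ changes $y$ by a bounded factor. Hence $y(z')\asymp y(z)$ when $|z'-z|\le d(z)/8$. A uniform curve from $z$ to $w$ is traversed in at most $C\log\Lambda(z,w)$ such steps. This proves (a) and (b).

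Both $F-a$ and $rF'$ are bounded by an absolute constant on $B(z,d(z)/2)$, and each has modulus at least $e^{-Cy(z)}$ at some point $z'\in B(z,r/2)$. The submean inequality on $B(z',2r)\supset B(z,r)$ gives (c).
\end{proof}

\subsection{The tree of clusters}

Let $\lambda=A+1$, and let $\lambda'$ be a sufficiently large constant depending on $A$. A disk component of $E$ is \emph{$r$-large} if its radius is at least $\lambda'r$. Let $E(r)$ be the union of $E$ with the closed $\lambda r$-neighborhoods of the $r$-large disks, and let $U(r)$ be the open $r$-neighborhood of $E(r)$. Then $d<(\lambda+1)r$ on $U(r)$.

\begin{lemma}\label{lem:clusters}
A component $X$ of $U(r)$ contains at most one $r$-large disk. If it contains one, then $X$ lies in the $Cr$-neighborhood of that disk. Otherwise $\diam X\le Cr$.
\end{lemma}

\begin{proof}
Uniformity has two consequences for every $s>0$. Each point of $\overline\Omega$ is within $Cs$ of a point where $d\ge s$. Two points where $d\ge s$ are joined by a uniform curve on which $d\ge s/(A+1)$.

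Suppose that $X$ contains an $r$-large disk $\Delta$, and put $s=(A+1)(\lambda+2)r$. Take points along $\partial\Delta$ with spacing about $s$, move each to a nearby point where $d\ge s$, and join consecutive points. The resulting closed curve misses $U(r)$ and lies within $Cs$ of $\partial\Delta$. If $\lambda'$ is large, it winds once around the center of $\Delta$. So $X$ lies in the $Cs$-neighborhood of $\Delta$, which has no room for a second $r$-large disk.

Suppose now that $X$ contains no $r$-large disk. Then $X\subset\{d<r\}$, and $X$ misses the $\lambda r$-neighborhoods of all $r$-large disks. Put $s=\lambda'r$, fix $x\in X$, and take points with spacing at most $s$ on a circle about $x$ whose radius is a large multiple of $s$. Move those within $s$ of $\overline\Omega$ to nearby points where $d\ge s$. The others lie in $r$-large disks, at depth greater than $s$. Join two consecutive points of the first kind by a uniform curve, and two of the second kind by a segment. In the mixed case, go by a segment from the point in the disk to a point $\zeta\in\Omega$ within $r$ of the nearest boundary point of the disk, and continue along a uniform curve. On this curve $d\ge r$, except within $Ar$ of $\zeta$. All these paths miss $X$ and have length at most $Cs$. They form a closed curve that winds once around $x$, so $\diam X\le Cs$.
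\end{proof}

Let $r_n=\rho^n$, where the small number $\rho=\rho(A)$ satisfies $(\lambda+1)\rho\le1/100$ and is fixed in Section~\ref{subsec:ordinary}. Constants may depend on $\rho$ unless we say otherwise. After a dilation, $\diam E$ is as small as we please. Then $U(r_0)$ is connected, and we call it the \emph{root}.

A \emph{node} of level $n\ge0$ is a component $X$ of $U(r_n)$ that contains no $r_{n-1}$-large disk, and we write $r_X=r_n$. The node is \emph{circular} if it contains an $r_n$-large disk, and \emph{ordinary} otherwise. In both cases $\diam X\asymp r_X$, and for ordinary nodes the constants do not depend on $\rho$. The \emph{children} of $X$ are the maximal nodes of higher level contained in $X$. We write $Q\prec X$ if $Q$ is a child of $X$, and $[X:Y]$ for the number of generations from $X$ to a node $Y\subset X$.

The children of an ordinary node of level $n$ are all the components of $U(r_{n+1})$ that it contains. Let $X$ be circular, with disk $\Delta$, and for $j\ge n$ let $X_j$ be the component of $U(r_j)$ containing $\Delta$. By Lemma~\ref{lem:clusters}, the children of $X$ of level $j+1$ are the components of $U(r_{j+1})$ in $X_j$ other than $X_{j+1}$. Hence $\dist(Q,\Delta)\asymp r_Q$ for $Q\prec X$.

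For a node $X$ put $d_X(z)=\dist(z,E(r_X)\cap X)$, so that $X=\{d_X<r_X\}$. The rest of $E(r_X)$ lies in $\{d_X\ge2r_X\}$, and the children of $X$ lie in $X^\flat=\{d_X\le r_X/100\}$. We use two collars,
\[
R^0(X)=\{r_X/6\le d_X\le3r_X/2\}\subset R(X)=\{r_X/8\le d_X\le7r_X/4\},
\]
on which $d\asymp r_X$, and the set
\[
V_X=\{d_X\le r_X/2\}\setminus\bigcup_{Q\prec X}\{d_Q<r_Q/8\},
\]
which contains the collars of the children. Fix $\zeta_X\in E\cap X$ and a point $z_X$ with $d_X(z_X)=r_X/2$, and write $\theta_X=\theta(z_X)$ and $y_X=y(z_X)$. Finally, fix smooth functions $\varphi_X$ and $\widetilde\varphi_X$ with values in $[0,1]$ and gradients $O(1/r_X)$. The first equals $1$ on $\{d_X\le r_X/5\}$ and is supported in $\{d_X\le r_X/4\}$. The second equals $1$ on $\{d_X\le r_X/3\}$ and is supported in $\{d_X\le r_X/2\}$.

\subsection{Test functions}

Fix an integer $n_*\ge2$, and put $r_*=r_{n_*}$ and $Z=\Cbar\setminus U(r_*)$. We discard all nodes of level at least $n_*$, so that the tree is finite. From here on, the children of $X$ and the set $V_X$ refer to this finite tree. No constant will depend on $n_*$.

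The Cauchy transform of a measure $\nu$ is $\Ca\nu(z)=\pi^{-1}\int(z-\zeta)^{-1}\,d\nu(\zeta)$, and $\db\Ca\nu=\nu$. A \emph{test function} is a function $k=\Ca\sigma$ that vanishes on $U(r_*)$, where $\sigma$ is a complex measure on $\partial Z$. For each node, $X\cap\supp\sigma\subset X^\flat$, and $k$ is analytic near $R(X)$. Put
\[
X'=X\setminus\bigcup_{Q\prec X}Q,\qquad s(X)=|\sigma|(X').
\]

Let $K=kG$, where $G$ is a bounded analytic function in $\Omega$ with values in a finite-dimensional normed space. The norm is Euclidean unless another one is named. Constants may depend on the dimension and on a bound for $G$, both of which are controlled in every application. We have $K=\Ca\nu$ with $\nu=\nu_K=G\sigma$. Define
\begin{gather*}
D_K(X)=\sum_{Q\prec X}|\nu(Q)|+|\nu|(X')-|\nu(X)|+s(X),\\
\wD_K(X)=\sum_{Y\subset X}2^{-[X:Y]}D_K(Y),\qquad
m_K(X)=\sum_{Y\subset X}2^{-[X:Y]}\bigl(|\nu(Y)|+s(Y)\bigr).
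\end{gather*}
Clearly $s(X)\le D_K(X)\lesssim m_K(X)$ and $s(X)+\sum_{Q\prec X}m_K(Q)\le2m_K(X)$. Sums of $D_K$ telescope, and therefore
\begin{equation}\label{eq:telescope}
\sum_X\wD_K(X)\lesssim\|\sigma\|,\qquad m_K(X)\lesssim|\nu(X)|+\wD_K(X).
\end{equation}
If $\psi$ is a Lipschitz function on $X^\flat$, then
\begin{equation}\label{eq:lipschitz}
\Bigl|\int_X\psi\,d\nu-\psi(\zeta_X)\nu(X)\Bigr|\lesssim r_X\Lip(\psi)\,m_K(X).
\end{equation}
Indeed, the difference is the sum over $Y\subset X$ of
\[
\int_{Y'}(\psi-\psi(\zeta_Y))\,d\nu+\sum_{Q\prec Y}(\psi(\zeta_Q)-\psi(\zeta_Y))\nu(Q),
\]
and $\diam Y\lesssim2^{-[X:Y]}r_X$.

Fix an integer $q\ge2\beta+2$. We measure $K$ on the collars by
\begin{gather*}
\kappa^0_K(X)=r_X\sup_{R^0(X)}|K|,\qquad\kappa_K(X)=r_X\sup_{R(X)}|K|,\\
\eta_K(X)=r_X\min_P\sup_{R(X)}|K-P|,\qquad\Phi_K(X)=\frac{\eta_K(X)^2}{\kappa_K(X)},
\end{gather*}
where $P$ runs over the vector polynomials of degree less than $q$, and $0/0=0$. Thus $\Phi_K\le\eta_K\le\kappa_K$. Since $\nu(X)=-\int K\db\varphi_X$, we also have
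\begin{equation}\label{eq:flux}
|\nu(X)|\lesssim\kappa_K^0(X).
\end{equation}

The function $h=K-\Ca(\nu|_X)$ is analytic in $\{d_X<1.9\,r_X\}$, and \eqref{eq:lipschitz} gives $r_X|K-h|\lesssim m_K(X)$ on $R(X)$. Let $P$ attain the minimum in $\eta_K(X)$. By the maximum principle,
\begin{equation}\label{eq:h}
r_X|h|\lesssim\kappa^0_K(X)+m_K(X),\qquad r_X|h-P|\le\eta_K(X)+Cm_K(X)
\end{equation}
on $\{d_X\le3r_X/2\}$.

For a polynomial $x$ write $K[x]=k\,x(F)\,(1,F,\dots,F^q)$.

\begin{lemma}\label{lem:lower}
If $x$ has bounded degree and its coefficient vector has norm comparable to $1$, then $\theta_X^C\kappa_k^0(X)\lesssim\Phi_{K[x]}(X)$ for every node $X$.
\end{lemma}

\begin{proof}
Write $K=K[x]$ and $r=r_X/100$. Cauchy's estimates and the identity
\[
q!\,k\,x(F)(F')^q=\sum_{j=0}^q\binom qj(-F)^{q-j}\bigl(k\,x(F)F^j\bigr)^{(q)}
\]
show that $r|k\,x(F)(rF')^q|\lesssim\eta_K(X)$ on $B(z,r)$ for every $z\in R^0(X)$. Also $|x(F)|\gtrsim\prod|F-a|$, where $a$ runs over the zeros of $x$ with $|a|\le2$. The submean inequality for $\log|k|$ and Lemma~\ref{lem:harnack} now give $\kappa^0_k(X)\lesssim\theta_X^{-C}\eta_K(X)$. A polynomial of degree less than $q$ is controlled on $R(X)$ by its values on $B(z_X,r_X/4)\subset R^0(X)$. Hence $\kappa_K(X)\lesssim\eta_K(X)+\kappa_k^0(X)\lesssim\theta_X^{-C}\eta_K(X)$, and the lemma follows.
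\end{proof}

\subsection{Hankel matrices}

A \emph{subtree} with top $T$ is a family $\cT$ of nodes in $T$ that contains $T$ and every node between $T$ and one of its members. Let $\partial\cT$ consist of those children of members of $\cT$ that are not in $\cT$. An \emph{antichain} is a family of disjoint nodes.

Given integers $p\ge1$ and $l\ge0$, let $D^*$ and $\wD^*$ be the quantities $D$ and $\wD$ for the matrix function $k\,(F^{i+j})_{0\le i,j\le p+l}$ with the trace norm $\|\cdot\|_1$. In the next lemma $F$ may be constant.

\begin{lemma}\label{lem:hankel}
Let $\cT$ be a subtree with top $T$, and set
\[
a=F(z_T),\qquad K=k(F-a)^{2p}(1,F,\dots,F^l),\qquad M=\kappa^0_{k(F-a)^p}(T)+\sum_{X\in\cT}\wD^*(X).
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{X\in\mathcal A}|\nu_K(X)|\lesssim M$ for every antichain $\mathcal A\subset\cT\cup\partial\cT$.
\item $\sum_{X\in\cT}\wD_K(X)\lesssim M$.
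\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(X)=(\int_XF^{i+j}\,d\sigma)_{i,j}$ and $\kappa=\kappa^0_{k(F-a)^p}(T)$. Identify the polynomials of degree at most $p+l$ with their coefficient vectors, so that $x^tH(X)x'=\int_Xx(F)x'(F)\,d\sigma$. Let $\Pi$ be the orthogonal projection onto the multiples of $(w-a)^p$, and put
\[
H_1=\Pi^tH\Pi,\qquad H_2=(I-\Pi^t)H(I-\Pi).
\]
The matrix $H_1+H_2$ is the average of $H$ and $(2\Pi^t-I)H(2\Pi-I)$, and the trace norm is additive on these two blocks. Hence $\|H_1\|_1+\|H_2\|_1\le\|H\|_1$. Moreover $|\nu_K(X)|\lesssim\|H_1(X)\|_1$, and \eqref{eq:flux} gives $\|H(T)-H_2(T)\|_1\lesssim\kappa$. For any subtree $\cT'$ with top $T$, additivity yields
\begin{align*}
\sum_{\partial\cT'}\|H(X)\|_1&\le\|H(T)\|_1+\sum_{\cT'}D^*(X),\\
\sum_{\partial\cT'}\|H_2(X)\|_1&\ge\|H(T)\|_1-C\kappa-C\sum_{\cT'}s(X).
\end{align*}
Subtracting, and then telescoping the sum of $D_K$, we obtain
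\begin{equation}\label{eq:hankel}
\sum_{\partial\cT'}|\nu_K(X)|+\sum_{\cT'}D_K(X)\lesssim\kappa+\sum_{\cT'}D^*(X).
\end{equation}
For (a), let $\cT'$ consist of the nodes of $\cT$ that strictly contain a member of $\mathcal A$; the case $\mathcal A=\{T\}$ is \eqref{eq:flux}. For (b), let $\cT'$ be $\cT$ enlarged by $j$ generations, multiply \eqref{eq:hankel} by $2^{-j}$, and sum over $j\ge0$.
\end{proof}

\section{Estimates for one generation}\label{sec:one}

In this section $K=kG$ and the node $X$ are fixed. We drop the subscript $K$, and we write $m,\kappa,\kappa^0,\eta$ for the values of these quantities at $X$. The function $h$ and the polynomial $P$ are those in \eqref{eq:h}.

\subsection{Ordinary nodes}\label{subsec:ordinary}

Here $C_0$ and $c_0$ denote varying constants that do not depend on $\rho$.

\begin{lemma}\label{lem:ordinary}
Let $X$ be ordinary and $Q\prec X$. Then
\[
\Phi(Q)\lesssim\kappa^0+m,\qquad\Phi(Q)\lesssim\Phi(X)+m.
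\]
If $Q$ is also ordinary, then $\Phi(Q)\le C_0\rho^{q+1}\Phi(X)+Cm$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:lipschitz} to each child of $X$, we get $r_X|K-h|\lesssim m$ on $R(Q)$. By \eqref{eq:h}, this proves the first inequality, and it proves the others when $\eta\lesssim m$. So we may assume that $\eta/m$ exceeds a large constant depending on $\rho$.

Let $Q$ be ordinary, so that $R(Q)\subset B(\zeta_Q,C_0\rho r_X)$. Let $P_1$ be the Taylor polynomial of $h$ at $\zeta_Q$ of degree less than $q$. Since $r_X|h-P|\le2\eta$ on $B(\zeta_Q,r_X)$, we have
\[
r_Q\sup_{R(Q)}|K-P_1|\le C_0\rho^{q+1}\eta,\qquad r_X\sup_{R(X)}|P_1|\ge\kappa-C_0\eta.
\]
As $R(Q)$ contains a disk of radius $r_Q/4$, it follows that
\[
\eta(Q)\le C_0\rho^{q+1}\eta,\qquad\kappa(Q)\ge c_0\rho^q(\kappa-C_0\eta).
\]
If $\kappa\le2C_0\eta$, use $\Phi(Q)\le\eta(Q)$. Otherwise $\kappa(Q)\ge c_0\rho^q\kappa/2$. In both cases $\Phi(Q)\le C_0\rho^{q+1}\Phi(X)$. For circular $Q$, the same argument with $P_1=P$ gives $\Phi(Q)\lesssim\Phi(X)$.
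\end{proof}

An ordinary node $X$ has at most $C_0\rho^{-2}$ children $Q$, and $y_Q^{-2}\le C_0\rho^{-2\beta}y_X^{-2}$ by Lemma~\ref{lem:harnack}(a). Since $q\ge2\beta+2$, we can now fix $\rho$ so small that
\begin{equation}\label{eq:ordinary}
\sum_{Q\prec X,\ Q\text{ ordinary}}y_Q^{-i}\Phi(Q)\le y_X^{-i}\bigl(\tfrac14\Phi(X)+Cm\bigr)\qquad(i=0,2).
\end{equation}

\subsection{Circular nodes}\label{subsec:circular}

Let $X$ be circular. After a similarity, its disk $\Delta$ is the closed unit disk and $r_X\asymp1$. For $|z|,|\zeta|>1$ write
\[
t(z)=|z|-1,\qquad z^*=1/\overline z,\qquad\ell=\ell(z,\zeta)=t(z)+t(\zeta)+|z-\zeta|.
\]
All pointwise estimates below are made in a fixed bounded annulus.

Since $K=0$ on $\Delta$, we have $h=-\Ca(\nu|_X)$ there. Applying \eqref{eq:lipschitz} to the children gives
\begin{equation}\label{eq:inside}
|h(z)|\lesssim\frac m{1-|z|}\qquad(|z|<1).
\end{equation}
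We may assume that $m>0$, since otherwise $K$ vanishes on $X$. The set $X$ is connected, so \eqref{eq:h}, \eqref{eq:inside} and the three circles theorem along a bounded chain of disks give the first inequality in
\begin{equation}\label{eq:hstar}
h_*:=\sup_X|h|\lesssim m^c(\kappa^0+m)^{1-c},\qquad\kappa\lesssim\Phi(X)+m.
\end{equation}
For the second, note that $|P|\lesssim\eta+m$ on $B(0,1/2)$, and hence $\kappa\lesssim\eta+m$.

From $K(z^*)=0$ we obtain, for $z\in X\setminus(\Delta\cup\supp\sigma)$,
\begin{equation}\label{eq:reflection}
\pi zK(z)=\int_X\cP(z,\zeta)\,d\nu(\zeta)+\pi\bigl(zh(z)-z^*h(z^*)\bigr),
\end{equation}
where
\[
\cP(z,\zeta)=\frac z{z-\zeta}-\frac1{1-\zeta\overline z}=\frac{|z|^2-1}{(z-\zeta)(\overline z-1/\zeta)}.
\]
We shall replace the integral by a Green potential. Green's function of $\Cbar\setminus\Delta$ is
\[
\mathcal G(z,w)=\frac12\log\Bigl(1+\frac{(|z|^2-1)(|w|^2-1)}{|z-w|^2}\Bigr).
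\]
Let $p_\zeta(z)$ be the average of $\mathcal G(z,w)/\log|\zeta|$ over $w\in B(\zeta,t(\zeta)/2)$, taken with a rescaling of a fixed smooth radial weight. Then $p_\zeta=0$ on $\partial\Delta$, $p_\zeta(\infty)=1$, and $\int\log|z|\,|\nabla^2p_\zeta|=2\pi$, where $\nabla^2$ is the Laplacian. With $t=t(z)$, we have
\begin{align}
|p_\zeta|+t|\nabla p_\zeta|&\lesssim t\ell^{-2},\label{eq:p1}\\
t|\nabla^2p_\zeta|+\bigl|\db p_\zeta+\zeta(1-\zeta\overline z)^{-2}\bigr|&\lesssim t(\zeta)\ell^{-3},\label{eq:p2}\\
|p_\zeta-\cP(\cdot,\zeta)|+t|\nabla(p_\zeta-\cP(\cdot,\zeta))|&\lesssim t\,t(\zeta)\ell^{-3}\qquad\text{if }|z-\zeta|\gtrsim\ell.\label{eq:p3}
\end{align}
If $\ell\asymp t(\zeta)$, each term separately has the stated size. If $\ell$ is much larger than $t(\zeta)$, then $p_\zeta=\mathcal G(\cdot,\zeta)/\log|\zeta|$. In that case both $p_\zeta$ and $\cP(\cdot,\zeta)$ equal $(|z|^2-1)|z-\zeta|^{-2}$ times a factor $1+O(t(\zeta)/\ell)$ whose gradient is $O(t(\zeta)/\ell^2)$.

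Define
\[
\widetilde\nu=\sum_{Q\prec X}\nu(Q)\delta_{\zeta_Q}+\nu|_{X'},\qquad\mu=\sum_{Q\prec X}m(Q)\delta_{\zeta_Q}+|\sigma|\big|_{X'},\qquad u=\int p_\zeta\,d\widetilde\nu(\zeta).
\]
Then $|\widetilde\nu|\lesssim\mu$ and $\|\mu\|\lesssim m$. On $X'\cap\supp\sigma$ we have $t\asymp r_*$. Let $V$ be the set of points of $V_X\setminus\Delta$ at distance at least $r_*$ from $X'\cap\supp\sigma$. It contains the collars of all the children.

Cover $X\setminus\Delta$ by Whitney boxes $W_j$ of the exterior of $\Delta$ in polar coordinates, with centers $z_j$ and sizes $t_j=t(z_j)$. Enlarge them by a fixed factor in the hyperbolic sense to polar boxes $W_j^*$, so that $W_j^*$ contains $Q\cup R(Q)$ whenever $Q\prec X$ and this set meets $W_j$. Let $W_j^{**}$ be a further fixed enlargement. The boxes $W_j^{**}$ have bounded overlap, and $t\asymp t_j$ on them. Let $B_j$ be the supremum over $W_j^{**}$ of
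\[
|(zh)'(z^*)|+|(zh)'(z)|+t^{-1}|zh(z)-z^*h(z^*)|,
\]
where the last two terms are included only if $d_X(z)\le r_X/2$. Then $B_j\lesssim h_*$. Put
\[
u_j=\sup_{W_j^*}|u|,\qquad\cE_j=t_jB_j+t_ju_j+\int\frac{t_j\,t(\zeta)}{\ell(z_j,\zeta)^3}\,d\mu(\zeta),\qquad a_j=t_j\sup_{W_j^*}|\nabla u|+\cE_j.
\]

\begin{lemma}\label{lem:green}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\pi zK-u|+t_j|\nabla(\pi zK-u)|\lesssim\cE_j$ on $W_j^*\cap V$.
\item $t_j|\db u|+t_j^2|\nabla^2u|\lesssim\cE_j$ on $W_j^{**}$.
\item $\sum_jt_j\cE_j\lesssim m+h_*$, and for all weights $0\le w_j\le1$,
\[
\sum_jw_j\frac{t_ja_j^2}{u_j+a_j}\lesssim D(X)+\sum_jw_jt_j\cE_j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $z\in V$ and $\zeta\in\supp\mu$ we have $|z-\zeta|\gtrsim\ell$, and $\cP(z,\cdot)$ has Lipschitz constant $O(t\,\ell(z,\zeta_Q)^{-3})$ on $Q^\flat$. So \eqref{eq:lipschitz} allows us to replace $\nu$ by $\widetilde\nu$ in \eqref{eq:reflection}, and \eqref{eq:p3} allows us to replace $\cP$ by $p_\zeta$. The gradient is treated in the same way.

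(b) Differentiating $\int_X(1-\zeta\overline z)^{-1}\,d\nu(\zeta)=-\pi z^*h(z^*)$ in $\overline z$ shows that
\[
\Bigl|\int_X\zeta(1-\zeta\overline z)^{-2}\,d\nu(\zeta)\Bigr|\lesssim B_j.
\]
Now use \eqref{eq:lipschitz} and \eqref{eq:p2}.

(c) By \eqref{eq:p1}, $u_j\lesssim\int t_j\ell^{-2}\,d\mu$. The area integrals of $t(z)\ell^{-2}$ and $t(\zeta)\ell^{-3}$ in $z$ are bounded, which gives the first assertion.

Let $\cH=(|\nabla u|^2-|\nabla|u||^2)/|u|$ where $u\ne0$, and $\cH=0$ elsewhere. Where $u\ne0$ we have $\nabla^2|u|\ge\cH-|\nabla^2u|$. Apply Green's formula with pole at $\infty$ to $(|u|^2+\varepsilon^2)^{1/2}$, and let $\varepsilon\to0$. Since $u=0$ on $\partial\Delta$ and $u(\infty)=\nu(X)$, we obtain
\begin{equation}\label{eq:hessian}
\int_{|z|>1}\cH\log|z|\le2\pi\bigl(\|\widetilde\nu\|-|\nu(X)|\bigr)\le2\pi D(X).
\end{equation}
Next, $|\nabla u|^2=2|\partial u|^2+2|\db u|^2$ and $|\nabla|u||\le|\partial u|+|\db u|$. Thus $|u|\cH\ge(|\partial u|-|\db u|)^2$ almost everywhere, and by (b),
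\begin{equation}\label{eq:gradient}
|\nabla u|\lesssim(|u|\cH)^{1/2}+\cE_j/t_j\qquad\text{a.e. on }W_j^{**}.
\end{equation}
Put $I_j=\cE_j+\int_{W_j^{**}}\cH$. By \eqref{eq:gradient}, the Dirichlet integral of $(|u|+\cE_j)^{1/2}$ over $W_j^{**}$ is $O(I_j)$. Poincar\'e's inequality shows that the mean of $|u|$ over $W_j^{**}$ is $O(u_j+I_j)$. The interior estimate for Poisson's equation, (b) and \eqref{eq:gradient} then give
\[
a_j\lesssim\frac1{t_j}\int_{W_j^{**}}|\nabla u|+\cE_j\lesssim\bigl(I_j(u_j+I_j)\bigr)^{1/2}.
\]
Consequently $a_j^2/(u_j+a_j)\lesssim I_j$, and (c) follows from \eqref{eq:hessian}.
\end{proof}

Set $\gamma=1/(8\beta)$.

\begin{lemma}\label{lem:circular}
If $X$ is circular, then $\sum_{Q\prec X}\Phi(Q)\lesssim m+h_*$. Moreover, for every $\varepsilon>0$,
\[
\sum_{Q\prec X}y_Q^{-2}\Phi(Q)\le\varepsilon y_X^{-2}\Phi(X)+C_\varepsilon\Bigl(D(X)+y_X^{-\gamma}m+\sum_{Q\prec X}y_Q^{-\gamma}m(Q)\Bigr).
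\]
\end{lemma}

\begin{proof}
Assign to each child $Q$ a box $W_j$ that meets it. Each box is used a bounded number of times. By Lemma~\ref{lem:green}(a), $K=u(z_j)/(\pi z_j)+O(a_j)$ on $R(Q)$. Hence $\eta(Q)\lesssim t_ja_j$ and $\kappa(Q)\gtrsim t_j(u_j-Ca_j)$, so that
\[
\Phi(Q)\lesssim\frac{t_ja_j^2}{u_j+a_j}.
\]
The first assertion follows from Lemma~\ref{lem:green}(c).

For the second, let $w_j$ be the largest $y_Q^{-2}$ among the children assigned to $W_j$, or $0$ if there are none. We must estimate $\sum w_jt_j\cE_j$. Since $y\ge1$, Lemma~\ref{lem:harnack}(a) gives, for every $Q'\prec X$,
\[
w_j\lesssim y_{Q'}^{-2\gamma}\Bigl(\frac{\ell(z_j,\zeta_{Q'})^2}{t_j\,t(\zeta_{Q'})}\Bigr)^{1/4},\qquad w_j\lesssim y_X^{-2\gamma}t_j^{-1/4},\qquad w_j\lesssim y_X^{-2}t_j^{-2\beta}.
\]
The area integrals of $t(z)^{-1/4}t(\zeta)^{3/4}\ell^{-5/2}$ and $t(z)^{3/4}\ell^{-2}$ are bounded. Hence the last two terms of $\cE_j$ contribute at most a constant times
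\[
y_X^{-2\gamma}m+\sum_{Q\prec X}y_Q^{-2\gamma}m(Q)+s(X).
\]

It remains to treat $B_j$. Put $L=\log(e+\kappa/m)$ and $\tau=r_X/(4L)$. By \eqref{eq:h}, \eqref{eq:inside} and the three circles theorem with radii $1-\tau$, $1+\tau$ and $1+r_X$, we have $|h|\lesssim mL$ for $|z|\le1+\tau$. Thus $B_j\lesssim mL^2$ when $t_j\le c/L$, and
\[
\sum_jw_jt_j^2B_j\lesssim y_X^{-2\gamma}mL^2+y_X^{-2}L^{2\beta}h_*.
\]
By \eqref{eq:hstar}, $L^{2\beta}h_*\le\varepsilon\kappa+C_\varepsilon m$. If $\kappa/m\le C_\varepsilon y_X^3$, then $L^2\le C'_\varepsilon y_X^\gamma$. Otherwise $mL^2\le C\kappa(m/\kappa)^{2/3}\le\varepsilon y_X^{-2}\kappa$, provided that $C_\varepsilon$ is large. The bound $\kappa\lesssim\Phi(X)+m$ completes the proof, after a change of $\varepsilon$.
\end{proof}

\subsection{The combined estimate}

Let $\Psi_K=\Phi_K$ on ordinary nodes and $\Psi_K=\varepsilon_0\Phi_K$ on circular nodes. Here $\varepsilon_0>0$ is so small that, by Lemma~\ref{lem:ordinary}, the circular children of an ordinary node satisfy \eqref{eq:ordinary} with $\Psi_K(Q)$ in place of $\Phi(Q)$. Lemmas~\ref{lem:ordinary} and~\ref{lem:circular}, together with \eqref{eq:ordinary} and \eqref{eq:hstar}, give the following.

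\begin{proposition}\label{prop:one}
Let $X$ be a node.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{Q\prec X}\Psi_K(Q)\lesssim\kappa_K^0(X)+m_K(X)$.
\item The same sum is at most $\frac12\Psi_K(X)+Cm_K(X)$ if $X$ is ordinary, and at most $Cm_K(X)+Cm_K(X)^c\Psi_K(X)^{1-c}$ if $X$ is circular.
\item $\sum_{Q\prec X}y_Q^{-2}\Psi_K(Q)\le\frac12y_X^{-2}\Psi_K(X)+CJ_K(X)$, where
\[
J_K(X)=\begin{cases}y_X^{-2}m_K(X)&\text{if $X$ is ordinary},\\[2pt]
D_K(X)+y_X^{-\gamma}m_K(X)+\sum_{Q\prec X}y_Q^{-\gamma}m_K(Q)&\text{if $X$ is circular}.\end{cases}
\]
\end{enumerate}
\end{proposition}

\section{The oscillation estimate}\label{sec:osc}

\begin{theorem}\label{thm:osc}
There is $p_0=p_0(A)$ such that, for every test function $k=\Ca\sigma$ and every nonconstant analytic function $F$ in $\Omega$ with $|F|\le1$,
\[
\sum_X\theta_X^{p_0}\kappa_k^0(X)\lesssim\|\sigma\|.
\]
\end{theorem}

\subsection{The direction of the moments}

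Let $\nu_0$, $D_0$, $\wD_0$ and $m_0$ refer to $K_0=k(1,F,\dots,F^{2q+1})$. We partition the tree into subtrees, starting with the root as the first top. Given a top $T$, choose a unit vector $\mathbf e=(e_0,\dots,e_{2q+1})$ with $\nu_0(T)=|\nu_0(T)|\,\mathbf e$. The $q+1$ equations
\[
\sum_{i=0}^{q+1}x_ie_{i+j}=0\qquad(0\le j\le q)
\]
have a solution of norm $1$. Put $x(w)=\sum x_iw^i$ and $K_T=K[x]$. Then $K_T$ is the image of $K_0$ under a linear map of bounded norm that annihilates $\mathbf e$. The next tops are the maximal nodes $X\subsetneq T$ such that
\begin{equation}\label{eq:stop}
m_{K_T}(X)\ge\theta_X^{C_1}\kappa_k^0(X),
\end{equation}
where $C_1$ is a large constant. Let $\cT$ be the subtree with top $T$ for which $\partial\cT$ consists of these nodes. Put $\omega(X)=1$ for ordinary $X$ and $\omega(X)=y_X$ for circular $X$.

\begin{lemma}\label{lem:stop}
If $C_1=C_1(A)$ is large enough, then
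\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{Q\prec X}\Psi_{K_T}(Q)\le e^{-\omega(X)/4}\Psi_{K_T}(X)$ for $X\in\cT\setminus\{T\}$, and
\item $\sum_T\theta_T^{2C_1}\kappa_k^0(T)\lesssim\|\sigma\|$, where the sum is over all tops.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since \eqref{eq:stop} fails at $X$, Lemma~\ref{lem:lower} gives $m_{K_T}(X)\lesssim\theta_X^{C_1-C}\Psi_{K_T}(X)$. Insert this in Proposition~\ref{prop:one}(b), and recall that $\theta_X=e^{-y_X}\le1/e$.

(b) Put $\alpha(Y)=|\nu_0(Y)|-\Re\langle\nu_0(Y),\mathbf e\rangle\ge0$. Then $\alpha(T)=0$, and $\sum_{Q\prec Y}\alpha(Q)\le\alpha(Y)+D_0(Y)$ for every $Y$. Therefore
\begin{equation}\label{eq:alpha}
\sum_{\partial\cT}\alpha(X)\le\sum_{\cT}D_0(X),\qquad\sum_{Y\subset X}2^{-[X:Y]}\alpha(Y)\lesssim\alpha(X)+\wD_0(X).
\end{equation}
Only the component of $\nu_0(Y)$ orthogonal to $\mathbf e$ contributes to $\nu_{K_T}(Y)$, so that $|\nu_{K_T}(Y)|^2\lesssim|\nu_0(Y)|\alpha(Y)$. Write $\alpha'=\alpha(X)+\wD_0(X)$. By the Cauchy--Schwarz inequality, \eqref{eq:telescope} and \eqref{eq:flux},
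\[
m_{K_T}(X)\lesssim(m_0(X)\alpha')^{1/2}+\alpha'\lesssim(\kappa_k^0(X)\alpha')^{1/2}+\alpha'.
\]
For $X\in\partial\cT$, this and \eqref{eq:stop} give $\theta_X^{2C_1}\kappa_k^0(X)\lesssim\alpha(X)+\wD_0(X)$. Now sum, using \eqref{eq:alpha} and \eqref{eq:telescope}. At the root, $\kappa_k^0\lesssim\|\sigma\|$ directly from $k=\Ca\sigma$.
\end{proof}

\subsection{Summation over a subtree}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
By Lemma~\ref{lem:harnack}(b), there is an integer $p=p(A)$ such that $|F-F(z_X)|^p\lesssim\theta_X^{2C_1}$ on $R(X)$ for every node $X$. Fix one of the subtrees $\cT$, with top $T$, and set
\[
K=K\bigl[(w-F(z_T))^{2p}\bigr],\qquad M=\theta_T^{2C_1}\kappa_k^0(T)+\sum_{X\in\cT}\bigl(\wD^*(X)+\wD_0(X)\bigr),
\]
where $\wD^*$ is taken with $l=q$. The conclusions of Lemma~\ref{lem:hankel} hold with this $M$. Since $\wD^*$ and $\wD_0$ do not depend on $\cT$, the sum of $M$ over all subtrees is $O(\|\sigma\|)$, by Lemma~\ref{lem:stop}(b) and \eqref{eq:telescope}.

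By Lemma~\ref{lem:lower}, we can fix $p_0\ge2C_1$ so that $\theta_X^{p_0}\kappa_k^0(X)\lesssim y_X^{-2}\Psi_K(X)$. It suffices to prove that
\[
S:=\sum_{X\in\cT}\theta_X^{p_0}\kappa_k^0(X)\lesssim M.
\]
Apply Proposition~\ref{prop:one}(a) at $T$, where $\kappa_K^0(T)+m_K(T)\lesssim M$. Apply Proposition~\ref{prop:one}(c) at the other nodes of $\cT$, sum, and absorb the terms with the factor $\frac12$. This gives $S\lesssim M+\sum_{\cT}J_K(X)$.

Call a node \emph{special} if it is circular, or if its parent is circular and has a larger value of $y$. In $J_K(X)$, the terms of the children with $y_Q\ge y_X$ have sum at most $2y_X^{-\gamma}m_K(X)$. In the remaining terms we use $m_K\lesssim|\nu_K|+\wD_K$. By Lemma~\ref{lem:hankel}, the terms $D_K$ and $\wD_K$ and the nodes of $\partial\cT$ contribute $O(M)$. Hence
\begin{equation}\label{eq:reduced}
S\lesssim M+\sum_{X\in\cT}y_X^{-2}|\nu_K(X)|+\sum_{X\in\cT\text{ special}}y_X^{-\gamma}|\nu_K(X)|.
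\end{equation}

For $j\ge0$ let $\mathcal L_j=\{X\in\cT:2^j\le y_X<2^{j+1}\}$. For $X\subset X_0$ put
\[
\omega(X_0,X)=\sum_{X\subsetneq Y\subsetneq X_0}\omega(Y).
\]
Let $B\ge1$ be a large constant. If $X\in\mathcal L_j$ and $X_0$ is the maximal node of $\mathcal L_j$ containing $X$, we call $X$ \emph{early} if $\omega(X_0,X)\le B2^j$, and \emph{late} otherwise.

A chain of early nodes of $\mathcal L_j$ has at most $B2^j+2$ members. At most $2B+3$ of them are special, because for each special node of $\mathcal L_j$, either the node or its parent has $\omega\ge2^j$. A family whose chains have at most $n$ members is a union of $n$ antichains. By Lemma~\ref{lem:hankel}(a), the contribution of all early nodes to \eqref{eq:reduced} is therefore at most
\[
C\sum_{j\ge0}B\,(2^{-j}+2^{-\gamma j})M\lesssim BM.
\]

To treat the late nodes, fix a maximal node $X_0$ of $\mathcal L_j$. By Lemma~\ref{lem:stop}(a) and Proposition~\ref{prop:one}(a), for every $i\ge1$,
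\[
\sum_{X\in\cT,\ [X_0:X]=i}e^{\omega(X_0,X)/4}\Psi_{K_T}(X)\le\sum_{Q\prec X_0}\Psi_{K_T}(Q)\lesssim\kappa_k^0(X_0)+\wD_0(X_0).
\]
Here $\omega(X_0,X)\ge i-1$, so we can sum over $i$ after replacing $1/4$ by $1/8$. For $X\in\mathcal L_j$, \eqref{eq:flux} and Lemma~\ref{lem:lower} give $|\nu_K(X)|\lesssim\kappa_k^0(X)\lesssim e^{C2^j}\Psi_{K_T}(X)$. Thus the sum of $|\nu_K(X)|$ over the late nodes of $\mathcal L_j$ in $X_0$ is at most
\[
Ce^{(C+2p_0-B/8)2^j}\bigl(\theta_{X_0}^{p_0}\kappa_k^0(X_0)+\wD_0(X_0)\bigr).
\]
Summing over $X_0$ and $j$, we find for large $B$ that
\[
S\le CBM+Ce^{C+2p_0-B/8}(S+M),
\]
where $C$ does not depend on $B$. The tree is finite, so $S<\infty$, and a large choice of $B$ gives $S\lesssim M$.
\end{proof}

\section{The corona solutions}\label{sec:solution}

\subsection{A smooth solution}

Let $f$ satisfy \eqref{eq:data}, and put $\varepsilon=\delta/20$. For a node $X$ set
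\[
f_X=f(z_X),\qquad o_X=\sup\{|f(z)-f_X|:z\in\Omega,\ \Lambda(z,z_X)\le C_2\}.
\]
The constant $C_2$ is so large that the set of these $z$ contains $R(X)$, contains $V_X\cap Z$ if $X$ is ordinary, and contains $z_Y$ if $X\prec Y$ and $Y$ is ordinary. Apply Lemma~\ref{lem:harnack}(b) and Theorem~\ref{thm:osc} to the nonconstant components of $f$. We obtain an integer $p$, fixed from now on, such that every test function satisfies
\begin{equation}\label{eq:Gamma}
\sum_X\Gamma(X)\lesssim\|\sigma\|,\qquad\Gamma(X)=o_X^p\,\kappa_k^0(X).
\end{equation}
We call $X$ \emph{rough} if $o_X>\varepsilon/2$. In that case $\kappa_k^0(X)\lesssim\Gamma(X)$.

We now make a new partition of the tree into subtrees, which does not depend on $k$. The root is a top, and the tops that follow a top $T$ are the maximal nodes $X\subset T$ with $|f_X-f_T|>\varepsilon$.

Write $w\cdot w'=\sum w_jw_j'$. For $a,w\in\C^N$ with $|w|>\delta/2$, let
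\[
\Xi(a,w)=\chi(|w-a|)\frac{\overline a}{w\cdot\overline a}+\bigl(1-\chi(|w-a|)\bigr)\frac{\overline w}{|w|^2},
\]
where $\chi$ is a smooth cutoff equal to $1$ on $[0,5\varepsilon]$ and to $0$ on $[6\varepsilon,\infty)$. Then $w\cdot\Xi(a,w)=1$, and $\Xi$ is analytic in $w$ for $|w-a|<5\varepsilon$. Let $\pi_b(a)=b+\chi_1(|a-b|)(a-b)$, where the smooth cutoff $\chi_1$ vanishes on $[0,2\varepsilon]$ and equals $1$ on $[3\varepsilon,\infty)$. Then $|\pi_b(a)-a|\le3\varepsilon$.

Let $X$ belong to the subtree with top $T$, and put $b=f_T$, so that $|f_X-b|\le\varepsilon$. Define
\[
g_X=\begin{cases}\Xi(b,f)&\text{if $X$ is ordinary},\\ \Xi(\pi_b(\widehat f\,),f)&\text{if $X$ is circular},\end{cases}
\qquad\widehat f=f+\sum_{Q\prec X}\widetilde\varphi_Q\,(f_Q-f).
\]
Let $\psi_X=\varphi_X-\sum_{Q\prec X}\varphi_Q$, where $\varphi_X$ is replaced by $1$ at the root. These functions form a partition of unity. Hence $\widetilde g=\sum_X\psi_Xg_X$ is smooth in $\Omega$, and it satisfies $|\widetilde g|\lesssim1$ and $f\cdot\widetilde g=1$. We take $\diam E$ so small that, by the Schwarz lemma at $\infty$, the oscillation of $f$ on $\{d\ge1/2\}$ is less than $\varepsilon$. Then $\widetilde g$ is analytic there.

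\begin{proposition}\label{prop:dual}
Let $v$ be one of the functions $\widetilde g_i\,\db\widetilde g_j$. Then $|\int_Zkv|\lesssim\|\sigma\|$ for every test function $k=\Ca\sigma$.
\end{proposition}

\subsection{The integral over a circular node}

The following lemma adapts Wolff's integration by parts.

\begin{lemma}\label{lem:wolff}
Let $X$ be circular, let $k'=kG$ with $G$ scalar and bounded, and put $K=k'(1,f)$. Let $\Theta$ be a function on $\C^N\times\C^N$ with $C^1$ norm $O(1)$, and let $\xi$ be a component of $\widehat f$ or its complex conjugate. Then
\[
\Bigl|\int_{\{\psi_X=1\}\cap Z}k'\,\Theta(\widehat f,f)\,\db\xi\Bigr|\lesssim\kappa_K^0(X)+m_K(X).
\]
\end{lemma}

\begin{proof}
Denote the right-hand side by $M$, and use the notation of Section~\ref{subsec:circular} for $K$. By Lemma~\ref{lem:green}(c) and \eqref{eq:hstar},
\begin{equation}\label{eq:boxes}
\sum_j\frac{t_ja_j^2}{u_j+a_j}+\sum_jt_j\cE_j\lesssim M.
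\end{equation}
Extend $\widehat f$ by the constant $f_Q$ to all of $\{d_Q\le r_Q/3\}$ for each child $Q$. The integrand vanishes on these sets, and it is understood to vanish outside $Z$. At a cost $O(\kappa_K^0(X))$ we may therefore integrate against $\varphi_X$ instead of over $\{\psi_X=1\}$. Let $\{\chi_j\}$ be a smooth partition of unity near $\supp\varphi_X\setminus\Delta$, subordinate to the boxes $W_j$, with $|\nabla\chi_j|\lesssim1/t_j$. We keep only the boxes that meet $\supp\varphi_X$.

Choose $t_*\asymp r_*$ so that $V_X\cap\{t\ge t_*\}\subset V\cap Z$. Call $j$ \emph{deep} if $W_j^*$ meets $\{t<t_*\}$. The deep boxes lie in a layer $\{0<t\le Ct_*\}$. By \eqref{eq:reflection} and \eqref{eq:lipschitz}, on $V_X\setminus\Delta$ we have
\[
|K(z)|\lesssim h_*+\int\frac{t(z)}{|z-\zeta|\,\ell}\,d\mu(\zeta).
\]
The integral of the right-hand side over the layer is $O(t_*M)$. Since $|\nabla\widehat f|\lesssim1/r_*$ on $Z$, the deep boxes contribute $O(M)$. Also, by \eqref{eq:p1},
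\begin{equation}\label{eq:layer}
\sum_{t_j\asymp t_*}t_ju_j\lesssim M.
\end{equation}

Suppose that $j$ is not deep. By Lemma~\ref{lem:green}(a), both $t_j|\nabla K|$ and the oscillation of $K$ are $O(a_j)$ on $W_j^*\cap V_X$. It follows that $|k'\nabla\widehat f|\lesssim a_j/t_j$ on $W_j\cap\supp\varphi_X$. Call $j$ \emph{good} if $u_j>C_3a_j$, where $C_3$ is large, and \emph{bad} otherwise. By \eqref{eq:boxes}, the sum of $t_j(u_j+a_j)$ over the bad boxes is $O(M)$, so these boxes contribute $O(M)$ as well.

On the good boxes write $u/(\pi z)=\widetilde k\,(1,\widetilde f\,)$. Since $|k'|\asymp|K|$, Lemma~\ref{lem:green} shows that $|\widetilde k|\asymp u_j$ on $W_j^*$ and that, on $W_j\cap\supp\varphi_X$,
\begin{equation}\label{eq:good}
|\widehat f-\widetilde f|+t_j|\nabla\widehat f|+t_j|\nabla\widetilde f|\lesssim\frac{a_j}{u_j},\qquad
t_j|\db\widetilde f|+t_j^2|\nabla^2\widetilde f|\lesssim\frac{\cE_j}{u_j}+\frac{a_j^2}{u_j^2}.
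\end{equation}
On $W_j\cap V_X$ we also have $k'\Theta(\widehat f,f)=\widetilde k\,\Theta(\widetilde f,\widetilde f\,)+O(a_j)$. By \eqref{eq:boxes}, it remains to estimate $\int\Upsilon\db\xi$, where
\[
\Upsilon=\varphi_X\Bigl(\sum_{j\text{ good}}\chi_j\Bigr)\widetilde k\,\Theta(\widetilde f,\widetilde f\,).
\]
This function has compact support in $\{|z|>1\}$. On a good box its gradient is $O(a_j/t_j)$, apart from the term containing $\nabla\sum_{\text{good}}\chi_j$. That term is supported in bad boxes and in deep boxes with $t_j\asymp t_*$, so its $L^1$ norm is $O(M)$ by \eqref{eq:layer} and the bound for the bad boxes. Hence \eqref{eq:boxes} and \eqref{eq:good} give
\begin{equation}\label{eq:wolff}
\int|\nabla\Upsilon|\bigl(|\widehat f-\widetilde f|+t|\nabla\widetilde f|\bigr)+\int|\Upsilon|\bigl(|\db\widetilde f|+t|\nabla^2\widetilde f|\bigr)\lesssim M.
\end{equation}
After an integration by parts, \eqref{eq:wolff} allows us to replace $\xi$ by the corresponding function $\widetilde\xi$ formed from $\widetilde f$. If $\widetilde\xi$ is a component of $\widetilde f$, we are done by \eqref{eq:wolff}. If it is the conjugate of a component, we use $\partial(z-z^*)=1$ and $|z-z^*|\asymp t$ to obtain
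\[
\int\Upsilon\,\db\widetilde\xi=-\int(z-z^*)\bigl(\partial\Upsilon\,\db\widetilde\xi+\tfrac14\Upsilon\nabla^2\widetilde\xi\,\bigr)=O(M).\qedhere
\]
\end{proof}

\subsection{The dual estimate}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
We integrate separately over the sets $\{\psi_X=1\}$ and over the transition regions $\{0<\varphi_Q<1\}\subset R^0(Q)$. Each bound below has sum $O(\|\sigma\|)$ over the tree, by \eqref{eq:Gamma} and \eqref{eq:telescope}. We write $\wD^*$ for the sum of the finitely many quantities of that name that arise from Lemma~\ref{lem:hankel}. The letter $b$ denotes the vector used in the definition of $g_X$.

\emph{Ordinary nodes.} On $\{\psi_X=1\}$ the function $v$ vanishes outside $V_X$. If $X$ is not rough, then $|f-b|\le2\varepsilon$ on $V_X\cap Z$, and $v=0$ there too. In any case $|v|\lesssim1/r_X$ on $\{\psi_X=1\}\cap Z$. Write $k=h+\sum_{Q\prec X}\Ca(\sigma|_Q)+\Ca(\sigma|_{X'})$. By \eqref{eq:lipschitz} and \eqref{eq:h}, a rough node contributes at most
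\[
\frac C{r_X}\int_{V_X}|k|\lesssim\kappa_k^0(X)+m_k(X)\lesssim\Gamma(X)+\wD_k(X).
\]

\emph{Circular nodes.} On $\{\psi_X=1\}$, outside the collars $R^0(Q)$ of the rough children, we have $|\widehat f-f|\le\varepsilon/2$. There $\Xi$ is analytic in its second argument, and so $v$ is a sum of $2N$ terms $\Theta(\widehat f,f)\db\xi$ as in Lemma~\ref{lem:wolff}. The coefficients $\Theta(a,w)$ vanish for $|a-b|\le2\varepsilon$. After multiplication by cutoffs in $|a-w|$ and $|w|$, they are smooth on $\C^N\times\C^N$ and vanish for $|w-f_X|\le\varepsilon/3$. On the collar of a rough child $Q$, both $v$ and these terms are $O(1/r_Q)$, which causes an error $O(\Gamma(Q))$.

With $x_i(w)=(w_i-f_i(z_X))^{2p}$, we can write
\[
\Theta=\sum_ix_i\Theta_i,\qquad\Theta_i=\frac{\overline{x_i}\,\Theta}{\sum_j|x_j|^2},
\]
and the $\Theta_i$ have bounded $C^1$ norms. Apply Lemma~\ref{lem:wolff} with $k'=kx_i(f)$. Clearly $\kappa_K^0(X)\lesssim\Gamma(X)$. Apply Lemma~\ref{lem:hankel} to the test functions $k$ and $kf_j$, with $\cT=\{X\}$, $F=f_i$ and $l=0$. Together with \eqref{eq:telescope}, it gives $m_K(X)\lesssim\Gamma(X)+\wD^*(X)$. The contribution of $X$ is thus at most a constant times
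\[
\Gamma(X)+\wD^*(X)+\sum_{Q\prec X}\Gamma(Q).
\]

\emph{Transition regions.} Let $Q\prec X$. On the transition region of $Q$ we have $\widetilde g=g_X+\varphi_Q(g_Q-g_X)$ and $|v|\lesssim1/r_Q$. If $Q$ is rough, the contribution is $O(\Gamma(Q))$. Suppose that it is not. Then $g_X=\Xi(a,f)$ and $g_Q=\Xi(a',f)$ on this region, with constant vectors $a$ and $a'$. Here $a=b$ if $X$ is ordinary and $a=\pi_b(f_Q)$ if $X$ is circular, while $a'=f_Q$ if $Q$ is a top and $a'=b$ otherwise. Both vectors are within $3\varepsilon$ of $f_Q$. If $Q$ is not a top, then $a=a'=b$ and $v=0$.

It remains to consider $Q\in\partial\cT$, where $\cT$ has top $T$ and $b=f_T$. Then
\[
v=H_1(f)\,\db\varphi_Q+H_2(f)\,\db(\varphi_Q^2),
\]
where $H_1$ and $H_2$ are analytic and uniformly bounded in the ball of center $f_Q$ and radius $\varepsilon$. Replace them by their Taylor polynomials at $f_Q$ of degree less than $p$, and integrate by parts. The contribution of $Q$ is at most a constant times
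\[
\Gamma(Q)+\sum_{|\mathbf n|<p}\Bigl|\int_Qf^{\mathbf n}\,d\sigma\Bigr|,
\]
where $\mathbf n$ is a multi-index. Since $Q$ is a top, $|f_i(z_Q)-b_i|>\varepsilon/\sqrt N$ for some $i$. Let $x$ be the Taylor polynomial of $(w-b_i)^{-2p}$ at $f_i(z_Q)$ of degree less than $p$. Then $1-(w-b_i)^{2p}x(w)$ has bounded coefficients and is divisible by $(w-f_i(z_Q))^p$. By \eqref{eq:flux},
\[
\Bigl|\int_Qf^{\mathbf n}\,d\sigma\Bigr|\lesssim\Gamma(Q)+\sum_{j<p}\Bigl|\int_Q(f_i-b_i)^{2p}f_i^{\,j}f^{\mathbf n}\,d\sigma\Bigr|.
\]
Apply Lemma~\ref{lem:hankel}(a) to the test function $kf^{\mathbf n}$, with $F=f_i$ and $l=p$. It bounds the sum of the last terms over $Q\in\partial\cT$ by a constant times $\Gamma(T)+\sum_{Y\in\cT}\wD^*(Y)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Let $v=\widetilde g_i\,\db\widetilde g_j$, and let $u_0=\Ca(\chi_0v)$, where the smooth function $\chi_0$ equals $1$ near $Z$ and vanishes near $E$. Suppose that a measure $\sigma$ on $\partial Z$ annihilates all functions analytic near $Z$. Then $k=\Ca\sigma$ is a test function, and Fubini's theorem gives $\int u_0\,d\sigma=-\int_Zkv$. By Proposition~\ref{prop:dual} and the Hahn--Banach theorem, we can subtract from $u_0$ a function analytic near $Z$ so that the difference $u_{ij}$ satisfies
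\[
\db u_{ij}=\widetilde g_i\,\db\widetilde g_j\quad\text{near }Z,\qquad|u_{ij}|\le C\quad\text{on }\partial Z.
\]
Set
\[
g_j=\widetilde g_j+\sum_i(u_{ji}-u_{ij})f_i.
\]
From $f\cdot\widetilde g=1$ and $f\cdot\db\widetilde g=0$ we see that $\sum_jf_jg_j=1$ and that each $g_j$ is analytic near $Z$. By the maximum principle, $|g_j|\le C(A,N,\delta)$ on $Z$. As $n_*\to\infty$, the interiors of the sets $Z$ increase to $\Omega\cup\{\infty\}$, and Montel's theorem gives the required solution in $\Omega$.
\end{proof}

\end{document}
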